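\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lmm}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\A{\mathfrak A}
\newcommand\B{\mathfrak B}
\newcommand\M{\mathfrak M}
\newcommand\N{\mathfrak N}
\newcommand\Z{\mathbf Z}
\newcommand\vac{\varnothing}
\newcommand\ket[1]{|#1\rangle}
\newcommand\bra[1]{\langle #1|}
\newcommand\pf{\noindent{\it Proof.} }
\newcommand\epf{ {\it End of Proof.}\bigskip}

\begin{document}

\begin{center}
{\LARGE\bf On Half-Chain Factors for\\[4pt]
Unique Ground States of Quantum Spin Chains}\\[14pt]
Claude. Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\bf Abstract:} We determine the von Neumann algebras generated by a half-chain in translationally invariant pure states of quantum spin chains. They are exactly the infinite injective factors with separable predual. Each of them occurs, with Haag duality, for the unique ground state of a translationally invariant nearest neighbour Hamiltonian, and all those not of type I occur in a single one-parameter family of such Hamiltonians. This disproves the conjecture that unique ground states of short range interactions give only the types I and $\mathrm{III}_1$.

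\medskip\noindent
{\bf Keywords:} UHF algebra, ground state, translational invariance, injective factor, Haag duality.\\
{\bf AMS subject classification:} 82B10, 46L36, 46L60

\section{Introduction.}

A pure state of an infinite spin chain is in general mixed on each half of the chain. The von Neumann algebra generated by one half records what kind of entanglement crosses the cut. For a gapped ground state this algebra is a factor of type I \cite{Hastings,Matsui}. For critical free fermion chains it is of type $\mathrm{III}_1$ (see \cite{KMSW1,LSW}). Keyl, Matsui, Schlingemann and Werner excluded type $\mathrm{II}_1$ for translationally invariant pure states and left open which other types can appear \cite{KMSW1,KMSW2}. In this paper we give the complete list of the algebras. We also show that the list does not shrink if the state has to be the unique ground state of a nearest neighbour Hamiltonian.

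We first fix notation. Let $\A$ be the UHF algebra $\bigotimes_{\Z}M_d(\mathbf C)$, let $\A_\Lambda$ be the subalgebra of a set of sites $\Lambda$, and let $\tau_x$ be the translation by $x$. For a state $\varphi$ with GNS representation $\pi_\varphi$ put
$$\M_R(\varphi)=\pi_\varphi(\A_{[1,\infty)})'',\qquad \M_L(\varphi)=\pi_\varphi(\A_{(-\infty,0]})''.$$
These are factors when $\varphi$ is pure. Haag duality is the equality $\M_R(\varphi)=\M_L(\varphi)'$. The mean entropy of a translationally invariant state is written $s(\varphi)$.

A {\em ground state} of a Hamiltonian $H$ is a state with $\varphi(A^*[H,A])\ge0$ for every local $A$. Uniqueness always refers to all states of $\A$, with no invariance or boundary condition imposed. A unique ground state of a translationally invariant Hamiltonian is pure and translationally invariant.

\begin{theorem}\label{th:main}
There exist an integer $d$ and elements $h_0=h_0^*$ and $h_1$ of $\A_{[0,1]}$ such that the nearest neighbour Hamiltonians
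\begin{equation}\label{eq:family}
H_\theta=\sum_{x\in\Z}\tau_x\bigl(h_0+e^{i\theta}h_1+e^{-i\theta}h_1^*\bigr)
\end{equation}
have the following property. For every injective factor $\M$ of type $\mathrm{II}_\infty$ or $\mathrm{III}$ with separable predual, there is a dense set of real $\theta$ for which $H_\theta$ has exactly one ground state $\varphi$, and
$$\M_R(\varphi)\cong\M,\qquad \M_R(\varphi)=\M_L(\varphi)'.$$
\end{theorem}

\begin{cor}\label{cor:list}
For a von Neumann algebra $\M$ the following are equivalent.

(i) $\M$ is an infinite injective factor with separable predual.

(ii) $\M\cong\M_R(\varphi)$ for a translationally invariant pure state $\varphi$ of a spin chain with $d\ge2$.

(iii) $\M\cong\M_R(\varphi)$ for the unique ground state $\varphi$ of a translationally invariant nearest neighbour Hamiltonian on such a chain.
\end{cor}

\begin{theorem}\label{th:ff}
Every factor in Theorem \ref{th:main} is also the half-chain algebra of the unique ground state of a translationally invariant frustration free interaction with $d=17$. The interaction may be chosen to decay faster than any prescribed positive function of the diameter.
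\end{theorem}

\begin{rmk}\rm
The question of types was restated as Question 2 of \cite{LSW}. The closest earlier work is that of Liu and Yi \cite{LY}. From quasifree states they obtained the hyperfinite factors of types $\mathrm{II}_\infty$ and $\mathrm{III}_\lambda$, $0<\lambda\le1$, with parent interactions of superpolynomial decay. They conjectured that a unique ground state of an exponentially decaying interaction gives type I or $\mathrm{III}_1$, and only type I if the interaction is frustration free. They proved this for free fermions. Theorems \ref{th:main} and \ref{th:ff} disprove both parts of the conjecture. They also cover every injective factor of type $\mathrm{III}_0$, including those which are not infinite tensor products of matrix algebras.

Our Hamiltonians are artificial, and we make no attempt to keep $d$ small in Theorem \ref{th:main}. We do not decide which factors occur for interactions that are both frustration free and of finite range.
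\end{rmk}

\begin{rmk}\label{rmk:duality}\rm
Haag duality was asserted for all translationally invariant pure states in \cite{KMSW2}. That proof contains a mistake (see \cite{Matsui}), and we do not use it. We use Theorem 2.2 of Liu and van Luijk \cite{LvL}: a translationally invariant pure state satisfies Haag duality if and only if its mean entropy is zero. Only the duality assertion of Theorem \ref{th:main} depends on this result.
\end{rmk}

\begin{rmk}\rm
Several devices below are borrowed. The hierarchy in Section \ref{sec:state} is that of a Toeplitz sequence \cite{JK}, and its fluctuating gaps are modelled on Ornstein's random spacers \cite{Ornstein}. Section \ref{sec:nn} uses the Feynman--Kitaev clock \cite{KSV}, whose one-dimensional versions are due to \cite{AGIK,GI}, and Bennett's history tape \cite{Bennett}. The aim of that section, replacing an algorithmic list of constraints by finitely many local rules, is analogous to Hochman's simulation theorem for subshifts \cite{Hochman}.
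\end{rmk}

\section{Gluing Property}\label{sec:glue}

We use two standard facts about ground states of finite range or exponentially decaying interactions (\cite{BR}, Theorems 6.2.52 and 6.2.58).

\medskip
(G1) For a finite set $I$, a ground state minimizes the sum of the interaction terms meeting $I$ among the states which agree with it on $\A_{I^c}$.

(G2) The translationally invariant ground states are the minimizers of the mean energy among translationally invariant states.

\medskip
A {\em constraint system} is a sequence of projections $P_j$, each localized in an interval of some length $\ell_j$. A state $\varphi$ {\em satisfies} $P_j$ if $\varphi(\tau_x(P_j))=0$ for all $x$. The system {\em determines} $\omega$ if $\omega$ is the only state satisfying every $P_j$. In that case $\omega$ is pure and translationally invariant. A Hamiltonian built from the $P_j$ could still have further ground states, containing a defect. The following property excludes them.

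\begin{df}
Suppose the system determines $\omega$. It has the gluing property with radii $R_1\le R_2\le\cdots$ if for each $k$ there is a channel from two copies of the interval $[-R_k,R_k]$ to one copy, as follows. Take two chains in the state $\omega\otimes\omega$. Form a new chain from the sites $x<-R_k$ of the first, the output of the channel, and the sites $x>R_k$ of the second. Then the state of the new chain satisfies $P_j$ for all $j\le k$.
\end{df}

\begin{lmm}\label{lmm:repair}
Assume the gluing property. Let $\B$ be $\mathbf C$ or the algebra of another spin chain. Let $\sigma$ be a state of $\B\otimes\A$ such that the averages of $\sigma|_{\A}\circ\tau_x$ over $[1,N]$ and over $[-N,-1]$ converge weakly$^*$ to $\omega$. Given $k$, $L$ and $\delta>0$, there are a finite interval $I\supset[-L,L]$ and a state $\tilde\sigma$, equal to $\sigma$ on $\B\otimes\A_{I^c}$, with the following property. Among the $\tau_x(P_j)$ whose interval meets $I$,

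(i) those with $j\le k$ have total expectation at most $\delta$ in $\tilde\sigma$;

(ii) for each $j>k$, at most $4R_j+2\ell_j$ have non-zero expectation in $\tilde\sigma$.
\end{lmm}

\pf Put $f=\sum_{j,y}2^{-j-|y|}\tau_y(P_j)$. The averages of $\sigma(\tau_x(f))$ tend to zero. So $\sigma(\tau_x(f))\to0$ along some sequences $x=a\to-\infty$ and $x=b\to\infty$. Along these, every limit point of $\sigma|_\A\circ\tau_x$ satisfies all constraints, and is therefore $\omega$.

Add an independent chain in the state $\omega$. At $a$ glue the old chain to the new one, and at $b$ glue the new chain to the old one. Let $\tilde\sigma$ be the result, and put $I=[a-R_k,b+R_k]$. A constraint lying between the two gluing intervals has expectation zero. At most $4R_k+2\ell_j$ translates of $P_j$ meet these intervals, which gives (ii). For $j\le k$ the expectations of these finitely many translates tend to zero along the two sequences, by the gluing property. This gives (i).\epf

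\begin{pro}\label{pro:ff}
Assume the gluing property, and let $0<w_j\le2^{-j}e^{-\ell_j}/(4R_j+2\ell_j)$. Then $\omega$ is the only ground state of $\sum_{j,x}w_j\tau_x(P_j)$.
\end{pro}

\pf By (G2), $\omega$ is the only translationally invariant ground state. Limit points of averages of translates of a ground state $\sigma$ are invariant ground states, so Lemma \ref{lmm:repair} applies to $\sigma$. By (G1), the energy in $\sigma$ of the terms meeting $I$ is at most $\delta+2^{-k}$. Since $k$, $L$ and $\delta$ are arbitrary, $\sigma$ satisfies every constraint.\epf

\section{The States $\omega_\theta$}\label{sec:state}

The plan of the proof of Theorem \ref{th:main} is as follows. We write a Markov chain $z_1,z_2,\ldots$ into a hierarchy of cells, so that $z_j$ is shared across the cut at the $j$-th length scale. A rigid hierarchy would break translational invariance, so we let the cells fluctuate in position. In this section we show that the resulting state is determined by local constraints. Its factor is computed in Section \ref{sec:factor}. In Section \ref{sec:nn} the constraints are replaced by a nearest neighbour Hamiltonian.

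\medskip
Put $r_j=4^j$, $N_0=1$ and $N_j=r_1\cdots r_j$. An {\em address} is a formal sum $a=\sum_{j\ge1}a_jN_{j-1}$ with digits $0\le a_j<r_j$. Addresses form a compact group under addition with carry. The {\em rank} of $a$ is the least $j$ with $a_j\ne0$, and is infinite for $a=0$.

Take $d=17$. The basis at a site consists of a blank and 16 {\em particles}. A particle carries four bits: a {\em marker}, two {\em bond bits} $b^-,b^+$, and a {\em spin}. A configuration assigns a basis element to every site. Its {\em skeleton} is obtained by forgetting the spins. Bounded Borel functions of the configuration act as diagonal operators in every representation of $\A$, and every state gives a probability measure on configurations.

A configuration is {\em $J$-regular} if the following conditions hold.

\medskip
(R1) No three consecutive sites are blank, and a particle at $x$ is followed by the next particle at $x+2+b^+-b^-$.

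(R2) The particles can be numbered consecutively modulo $N_J$ so that those of rank $j\le J$ have marker $j$ mod 2. The remaining ones, numbered 0, are the {\em $J$-leaders}. Of any two consecutive $J$-leaders, at least one has marker $J+1$ mod 2.

(R3) For $j\le J$, the bit $b^+$ of a particle of rank $j$ equals the bit $b^-$ of the next particle of rank $j$.

\medskip
Any $2N_J$ consecutive particles determine the numbering. Indeed, once the particles of rank $\ge j$ are known, those of rank $>j$ are every $r_j$-th among them. Only they can have marker $j+1$ mod 2, and one of any two consecutive ones does.

A $(J+1)$-regular configuration is $J$-regular. We call a configuration {\em regular} if it is $J$-regular for all $J$. Every particle then has an address, and this address can be read from any half-line containing the particle.

A pair of consecutive particles of the same rank is a {\em bond}, and their common bit in (R3) is its value. A bond {\em covers} the particles after its first end, up to and including its second end. Thus every particle is covered by one bond of each rank. In a $J$-regular configuration, the {\em nominal position} of a particle is its position minus the sum of the values of the $J$ bonds of rank $\le J$ covering it. By (R1), nominal positions increase in steps of 2, except after a $J$-leader, where the step is $2+b^+-b^-$.

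A {\em $J$-cell} consists of a $J$-leader and the next $N_J-1$ particles; a $0$-cell is a single particle. The {\em label} of a cell consists of the four bits of its leader. Its {\em body} consists of the bits $b^+$ and the spins of the other particles. At the nominal position of each leader we put a {\em mark} carrying the label and the body. We call the result the {\em $J$-tiling} of the configuration. Consecutive marks are at distance $2N_J+b^+-b^-$, where $b^\pm$ belong to the first label.

Conversely, every sequence of marks with these distances, with markers as in (R2), and with arbitrary bodies comes from exactly one $J$-regular configuration. At each site, the configuration and the tiling are determined by each other's values within distance
$$\rho=20N_J.$$
In particular, a configuration is $J$-regular as soon as each of its words of length $6\rho+1$ occurs in some $J$-regular configuration. Let $\Pi_J\in\A_{[-3\rho,3\rho]}$ be the projection onto these words.

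Replacing the body of a mark at $y$ changes the configuration only in $[y-\rho,y+\rho]$, in a way determined by the word on $[y-3\rho,y+3\rho]$. Hence a matrix $B$ indexed by bodies defines a local operator $B_{[y]}$. It acts as $B$ on the body of the mark at $y$, and it vanishes on words which are not $J$-regular or have no mark at $y$. The map $B\mapsto B_{[y]}$ is a $*$-homomorphism. The value of $J$ will be clear from the size of $B$.

\medskip
Next we specify the state of the spins. Enumerate by $s=1,2,\ldots$, computably and in order of increasing $j$, the triples $(j,z,w)$, where $j\ge1$, $z\in\{0,1\}^{j+1}$ and $w$ is a binary word of length less than $j$. Put $M_s=2^{s^2+10s}$, $c_0=\cos$ and $c_1=\sin$. For $z'\in\{0,1\}^j$ set
\begin{equation}\label{eq:kernel}
\gamma_j(z'|z)=\prod_{i=1}^jc_{z'_i}\bigl(M_{s(j,z,z'_1\cdots z'_{i-1})}\,\theta\bigr),\qquad p_j(z'|z)=\gamma_j(z'|z)^2.
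\end{equation}
Then $p_j$ is a stochastic kernel from $\{0,1\}^{j+1}$ to $\{0,1\}^j$.

We normalize total variation distance to be at most 1. The {\em diameter} of a kernel $p$ is the largest distance between two of the measures $p(\cdot|z)$; it is submultiplicative. We say that $\theta$ is {\em mixing} if, for every $j$, the diameter of $p_jp_{j+1}\cdots p_J$ tends to zero as $J\to\infty$. In that case the Markov chain generated downwards from any $z_J$ converges, as $J\to\infty$, to a unique law $\nu$ of sequences $(z_1,z_2,\ldots)$.

We define unit vectors $\Psi_j(z)$, $z\in\{0,1\}^j$, and $\Phi_j(z)$, $z\in\{0,1\}^{j+1}$, of the $N_j-1$ spins in the body of a $j$-cell. Start with $\Phi_0(z)=1$. In $\Psi_j(z)$, the spins of the $r_j-1$ particles of rank $j$ spell $z\,0\cdots0\,z$, and the body spins of each of the $r_j$ constituent $(j-1)$-cells are in the vector $\Phi_{j-1}(z)$. The two groups of $j$ spins holding $z$ are the {\em registers} of the cell. The $\Psi_j(z)$ are orthonormal, and we put
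$$\Phi_j(z)=\sum_{z'}\gamma_j(z'|z)\Psi_j(z').$$
Let $S_J$ be the projection onto the body vectors in which every bit $b^+$ is in the state $(\ket0+\ket1)/\sqrt2$ and the spins lie in the span of the $\Psi_J(z)$. Our constraints are the projections
\begin{equation}\label{eq:constraint}
P_J=1-\Pi_J+(1-S_J)_{[0]},\qquad J\ge1.
\end{equation}
Their entries are Laurent polynomials in $e^{i\theta}$ with coefficients in $\mathbf Q(i)$, and these polynomials are computable from $J$.

\begin{lmm}\label{lmm:basic}
(i) A state satisfying $P_J$ satisfies $P_j$ for $j<J$.

(ii) Some state satisfies all the $P_J$.

(iii) A translationally invariant state satisfying all the $P_J$ has mean entropy zero.
\end{lmm}

\pf (i) On $J$-regular configurations, $(1-S_j)_{[y]}$ is a finite sum over the position of a $J$-mark and the choice of a $j$-cell in its cell. Each term applies $1-S_j$ to that $j$-cell, and then the diagonal projection onto the event that its $j$-mark is at $y$. The first factor annihilates the range of $S_J$.

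(ii) Fix a $J$-tiling, and put the bodies of the marks in $[-L,L]$ in a vector of the range of $S_J$. A limit point as $L\to\infty$ satisfies $P_J$. Now use (i) and compactness.

(iii) A mark has 16 possible labels, the label fixes the position of the next mark, and $S_J$ has rank $2^J$. So the density matrix on $L$ sites has rank at most $C_J\,2^{(J+4)L/(2N_J-1)}$, where $C_J$ accounts for the ends of the interval. Let $L\to\infty$ and then $J\to\infty$.\epf

\begin{pro}\label{pro:unique}
If $\theta$ is mixing, the constraints (\ref{eq:constraint}) determine a state $\omega_\theta$. Its measure on configurations has the following properties.

(i) A given site holds a particle with probability $1/2$. Given that it does, the skeleton from this site onwards is that of a Haar distributed address and independent fair bond values.

(ii) The two registers of every cell agree. Given the skeleton, the registers of the $1$-cell, $2$-cell, \ldots\ containing any given particle have law $\nu$.
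\end{pro}

\pf Let $\varphi$ satisfy all constraints, let $\Omega$ be its GNS vector, and let $\mu$ be the law of the skeleton. Almost every configuration is regular.

{\em Step 1: the skeleton.} Flipping a given bit $b^+$ in the body of the $J$-mark at $y$, if there is such a mark, is a permutation of words which fixes $\Omega$. Hence, given the positions and spinless labels of the $J$-marks, the bonds of rank $\le J$ are independent fair bits. We condition on these data.

Fix a skeleton word $w$ consisting of $n$ particles, each followed by its blanks. For a particle $p$, let $t_p$ be the probability that $p$ and its $n-1$ successors spell $w$. If this event is possible, it prescribes at most $2n$ bonds. Given the event, the position of $p$ is its nominal position $y_p$, plus a constant $k_p\in[0,2n]$, plus a sum of $m_p\in[J-2n,J]$ independent fair bits. The conditional probability that $w$ begins at $x$ is therefore
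$$\sum_pt_p\,{\rm Bin}_{m_p}(x-y_p-k_p),$$
where ${\rm Bin}_m$ is the symmetric binomial distribution. The $y_p$ are distinct, the pair $(k_p,m_p)$ takes at most $(2n+1)^2$ values, and $\sum_i|{\rm Bin}_m(i+1)-{\rm Bin}_m(i)|=O(m^{-1/2})$. So the sum changes by $O(J^{-1/2})$ when $x$ is replaced by $x+1$. As $J$ is arbitrary, the $\mu$-probability that $w$ begins at $x$ does not depend on $x$.

We may thus compute this probability by averaging over a long interval, which gives the expected sum of the $t_p$ per unit length. A cell has $N_J$ particles and nominal length $2N_J+O(1)$. For all but $n$ particles in a cell, the $n$ particles starting at $p$ include no leader, and $t_p$ is the probability of $w$ for the address of $p$ and fair bonds. Letting $J\to\infty$ proves (i), and (i) determines $\mu$. Almost surely no particle has infinite rank.

{\em Step 2: the spins.} Let $F$ be the indicator of a Borel set of skeletons having a $j$-mark at $y$, and let $B$ act on the body spins of a $j$-cell. We claim that
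\begin{equation}\label{eq:spins}
\varphi(FB_{[y]})=\mu(F)\sum_z\nu(z_{j+1}=z)\,\langle\Phi_j(z),B\Phi_j(z)\rangle.
\end{equation}
For $J>j$, split $F$ according to the position $y'$ of the mark of the enclosing $J$-cell and the place of the $j$-cell in it. For each piece $F'$, the functional $B'\mapsto\varphi(F'B'_{[y']})$ on the body spins of the $J$-cell is positive and supported in the span of the $\Psi_J(z)$. The registers of the enclosing cells are not acted on by $B$, so cross terms between different values of these registers vanish. The restriction to the $j$-cell is therefore $\mu(F')$ times a mixture of the vector states of $\Phi_j(z_{j+1})$, where $z_{j+1}$ is generated downwards from some law of $z_J$. Letting $J\to\infty$ proves (\ref{eq:spins}). Assertion (ii) follows from it.

{\em Step 3: all matrix elements.} Let $A=\ket{w'}\bra w$, where $w,w'$ are words on an interval $I$ of at least three sites. In a regular configuration, the part outside $I$ determines the addresses on both sides of $I$, and hence the list of addresses inside $I$. Let $F_j$ be the indicator that the part outside $I$ completes both $w$ and $w'$ to regular configurations, with no $j$-leader in $I$. It depends only on the skeleton outside $I$, and by Step 1 we have $\varphi(A)=\lim_j\varphi(AF_j)$.

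On $F_j$ the two configurations have the same $j$-leaders, and hence the same mark positions and labels. They differ only in the body of the one $j$-cell that contains the particles of $I$. Thus $AF_j$ is a finite sum of operators $X_{[y]}B_{[y]}F$, where $X$ flips some bits $b^+$, and $B$ and $F$ are as in Step 2. This decomposition does not depend on $\varphi$. Since $X_{[y]}\Omega=1_{[y]}\Omega$, equation (\ref{eq:spins}) determines $\varphi(AF_j)$.\epf

\begin{lmm}\label{lmm:glue}
If $\theta$ is mixing, the constraints (\ref{eq:constraint}) have the gluing property with radii $R_J=4N_J^2+80N_J$.
\end{lmm}

\pf Put $n=2N_J$, $M=n^2+\rho$ and $R=M+3\rho=R_J$. Let $c,c'$ be $J$-regular configurations with tilings $D,D'$. Let $y$ be the first mark of $D$ in $[-M,M]$, and $y'$ the last mark of $D'$ there. Since $y'-y\ge n^2$, we can place marks from $y$ to $y'$, by a fixed rule, at distances $n$ or $n+1$. Give each of them the marker $J+1$ mod 2, spin 0, and bond bits fitting the distance to the next mark. Give them arbitrary bodies, collectively denoted by $f$.

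Together with the marks of $D$ to the left of $-M$ and those of $D'$ to the right of $M$, this is a $J$-tiling. Its configuration $c''(f)$ agrees with $c$ to the left of $-M-\rho$, and with $c'$ to the right of $M+\rho$. Put
$$e=\bigl(D|_{[-M,M]},\ D'|_{[-M,M]},\ c|_{[0,R]},\ c'|_{[-R,0]}\bigr),$$
and write $w,w',w''(f)$ for the words of $c,c',c''(f)$ on $[-R,R]$.

The triple $(w,w',f)$ determines $(w''(f),e)$. Conversely, $w''(f)$ determines the new tiling on $[-M-2\rho,M+2\rho]$, and hence $f$. Together with $e$ it determines $D$ on $[-M-2\rho,M]$, hence $c$ on $[-M-\rho,0]$, and hence $w$. The same holds for $w'$. Let $\zeta(f)$ be the coefficients of a tensor power of a fixed unit vector in the range of $S_J$. Then
$$V\ket{w,w'}=\sum_f\zeta(f)\,\ket{w''(f)}\otimes\ket e$$
is an isometry on the span of the pairs of $J$-regular words. Our channel applies $V$ and discards $e$. We complete it arbitrarily on the orthogonal complement.

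The output is $J$-regular, and the new bodies lie in the range of $S_J$. Replacing the body of a mark of $D$ at $x<-M$ leaves $e$ unchanged and makes the same replacement in $c''(f)$. So $V$ intertwines the operators $(1-S_J)_{[x]}$ of the first chain and of the new chain. The same holds for the second chain when $x>M$. Thus the output satisfies $P_J$, and Lemma \ref{lmm:basic} (i) completes the proof.\epf

\section{$\M_R(\omega_\theta)$}\label{sec:factor}

A probability measure $\nu$ on a countable product of finite sets defines a diagonal state of the corresponding tensor product of matrix algebras. Let $\N_\nu$ be the von Neumann algebra of its GNS representation. Let $\mathcal R$ be the hyperfinite $\mathrm{II}_1$ factor.

We call two factors with separable predual {\em stably isomorphic} if they become isomorphic after tensoring with $B(\ell^2)$. A factor is stably isomorphic to each of its non-zero corners, and stably isomorphic infinite factors are isomorphic. Recall also that two factor representations which are not disjoint generate isomorphic factors.

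\begin{pro}\label{pro:factor}
If $\theta$ is mixing, then $\N_\nu$ is a factor and $\M_R(\omega_\theta)$ has a corner isomorphic to $\mathcal R\otimes\N_\nu$.
\end{pro}

\pf Call an address $a$ {\em good} if $j\le a_j<r_j-j$ for all $j$. The good addresses have Haar measure $\prod_j(1-2j4^{-j})>0$. Let $\Xi$ be the set of restrictions to $[1,\infty)$ of those regular configurations that have a particle at site 1 whose predecessor has a good address $a$.

An element of $\Xi$ is divided into consecutive {\em zones}. Zone $j$ consists of the particles whose addresses agree with $a$ beyond the $j$-th digit and have $j$-th digit greater than $a_j$, together with the blanks following them. It is made of $r_j-1-a_j\ge j$ whole $(j-1)$-cells. It contains the second register of its $j$-cell, while the first register lies to the left of the cut.

One bond of each rank $\le j$ enters zone $j$ from the left, and one leaves it to the right. The entering bonds of rank $<j$ come from zone $j-1$. The entering bond of rank $j$ comes from the left of the cut, and we denote its value by $b_j$.

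Write $\alpha_j=(a_j,b_j,z_j)$, where $z_j\in\{0,1\}^j$. For $u\in\{0,1\}^{j-1}$ and $v\in\{0,1\}^j$ define a unit vector $\chi_j(\alpha_j;u,v)$ of zone $j$ as follows. The entering bonds have values $(u,b_j)$, and the leaving bonds have values $v$. The bonds with both ends in the zone are in uniform superposition. The spins are as in the product vector $\Psi_j(z_j)$. For $\alpha=(\alpha_1,\ldots,\alpha_J)$ define by concatenation, starting from the empty word,
\begin{equation}\label{eq:prefix}
\ket{\alpha,\alpha_{J+1};v'}=2^{-J/2}\sum_{v\in\{0,1\}^J}\ket{\alpha;v}\otimes\chi_{J+1}(\alpha_{J+1};v,v').
\end{equation}
By (R1), all words occurring in $\ket{\alpha;v}$ have the same length,
\begin{equation}\label{eq:length}
2(N_J-1)+\sum_{j\le J}v_j-\Lambda(\alpha),\qquad \Lambda(\alpha)=\sum_{j\le J}(2a_jN_{j-1}+b_j).
\end{equation}
These are unit vectors, and different pairs $(\alpha,v)$ involve disjoint sets of words.

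The {\em $J$-tail} of an element of $\Xi$ consists of the zones $J+1,J+2,\ldots$, with their positions. It determines $v$ and the length (\ref{eq:length}), and hence the value $\lambda$ of $\Lambda$. Conversely, every word of every $\ket{\alpha;v}$ with $\Lambda(\alpha)=\lambda$ completes this tail to an element of $\Xi$. Let $T_{v,\lambda}$ be the diagonal projection onto the $J$-tails with these data. It acts on the sites beyond the length (\ref{eq:length}).

Let $\mathfrak C_J$ be the algebra of matrices $C$, indexed by the $\alpha$, which commute with $\Lambda$. Then
$$\beta_J(C)=\sum_{v,\lambda}\ \sum_{\Lambda(\alpha)=\Lambda(\alpha')=\lambda}C_{\alpha'\alpha}\,\ket{\alpha';v}\bra{\alpha;v}\otimes T_{v,\lambda}$$
defines a $*$-homomorphism of $\mathfrak C_J$ into $\M_R=\M_R(\omega_\theta)$. Put $E_J=\beta_J(1)$. Equation (\ref{eq:prefix}) gives
\begin{equation}\label{eq:compat}
\beta_J(C)E_{J+1}=\beta_{J+1}(C\otimes1).
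\end{equation}

Next let $A\in\A_{[1,n]}$ and $N_{J-1}\ge n$. Two elements of $\Xi$ which agree beyond $n$ have the same $J$-tail, because both tails begin at the first $J$-leader beyond $n$. The $J$-tail determines $v$, $\lambda$ and $\alpha_{J+1}$. So (\ref{eq:prefix}) also gives
\begin{equation}\label{eq:compress}
E_{J+1}AE_{J+1}=\beta_{J+1}(C\otimes1),\qquad C_{\alpha'\alpha}=2^{-J}\sum_v\bra{\alpha';v}A\ket{\alpha;v},
\end{equation}
where $C_{\alpha'\alpha}=0$ unless $\Lambda(\alpha')=\Lambda(\alpha)$.

By (\ref{eq:compat}), the $E_J$ decrease to a projection $E\in\M_R$, and $C\mapsto\beta_J(C)E$ defines a $*$-homomorphism $\beta$ of the inductive limit $\mathfrak C$ of the $\mathfrak C_J$ into $E\M_RE$. By (\ref{eq:compress}), its range is weakly dense. Since $\Lambda$ does not involve the $z_j$, we have
$$\mathfrak C=\mathfrak F\otimes\bigotimes_jM_{2^j}(\mathbf C).$$
Here $\mathfrak F$ is an AF subalgebra, containing the diagonal, of the UHF algebra of the variables $(a_j,b_j)$. Let ${\rm tr}$ be the trace which $\mathfrak F$ inherits.

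We now compute $\omega_\theta\circ\beta_J$. The state is carried by the regular configurations in which the two registers of each cell agree. In such a configuration the left half determines $\alpha$. Hence $\omega_\theta(\beta_J(\ket{\alpha'}\bra\alpha))=0$ for $\alpha'\ne\alpha$.

Let $D_\alpha$ be the diagonal projection onto the event that the right half is in $\Xi$ and has data $\alpha$. Then $\beta_J(\ket\alpha\bra\alpha)$ is the product of $D_\alpha$ with projections that prescribe the state of the spins of zones $1,\ldots,J$ and of the bonds with both ends in these zones. They commute with $D_\alpha$, and they fix $D_\alpha\Omega$ by the constraint $P_J$. So the expectation is $\omega_\theta(D_\alpha)$, which is given by Proposition \ref{pro:unique}. We obtain
$$\omega_\theta\circ\beta=\tfrac12\prod_j(1-2j4^{-j})\cdot({\rm tr}\otimes\nu).$$
Thus the factor representation $\beta$ contains the GNS representation of ${\rm tr}\otimes\nu$, and
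$$E\M_RE\cong\pi_{\rm tr}(\mathfrak F)''\otimes\N_\nu.$$
Both algebras on the right are then factors. The first is finite, hyperfinite and infinite dimensional, so it is $\mathcal R$.\epf

\begin{lmm}\label{lmm:theta}
Let $\M$ be as in Theorem \ref{th:main}. Every open interval contains a mixing $\theta$ for which $\N_\nu$ is stably isomorphic to $\M$.
\end{lmm}

\pf By the classification of injective factors \cite{Connes,Haagerup,Krieger}, $\M$ is the factor of the orbit relation of an ergodic non-singular transformation. This relation is hyperfinite, so it is isomorphic to the restriction of the tail relation of $\{0,1\}^{\mathbf N}$ to a Borel subset (\cite{DJK}, Theorem 7.1). Let $\nu_0$ be the image probability measure. Its tail $\sigma$-algebra is trivial.

Let $\bar\nu_0$ be a strictly positive convex combination of the translates of $\nu_0$ under $\bigoplus\Z_2$. The factor $L^\infty(\bar\nu_0)\rtimes\bigoplus\Z_2$ is generated by a representation of $\bigotimes M_2(\mathbf C)$ in which the diagonal state $\nu_0$ is normal, and it has $\M$ as a corner. So $\N_{\nu_0}$ is stably isomorphic to $\M$. We approximate $\nu_0$ in three steps.

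First, group the coordinates into consecutive finite blocks $Y_1,Y_2,\ldots$, with $Y_1$ a single bit. Put $\epsilon_i=2^{-i-8}$. By martingale convergence and tail triviality, we can take $Y_{i+1}$ so long that each of the pairs
$${\rm law}(Y_i|Y_{i+1}),\quad {\rm law}(Y_i|Y_{i+1},Y_{i+2},\ldots)$$
and
$${\rm law}(Y_i),\quad {\rm law}(Y_i|Y_{i+2},Y_{i+3},\ldots)$$
has mean distance at most $\epsilon_i$. Let $q_i$ be the kernel ${\rm law}(Y_i|Y_{i+1})$. Then $q_iq_{i+1}(\cdot|Y_{i+2})$ has mean distance at most $2\epsilon_i$ from ${\rm law}(Y_i)$.

For odd $i$, consider the values $y$ of $Y_{i+2}$ for which this distance exceeds $1/4$. They have probability at most $8\epsilon_i$. For these $y$, replace $q_{i+1}(\cdot|y)$ by ${\rm law}(Y_{i+1})$. After this change $q_iq_{i+1}$ has diameter at most $1/2$ for every odd $i$. Coupling step by step, we see that the chain generated downwards from $Y_m$ by the new kernels is within $9\sum\epsilon_i<1/20$ of ${\rm law}(Y_1,\ldots,Y_m)$.

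Second, choose $1=j_1<j_2<\cdots$ so that the alphabet of $Y_i$ injects into $\{0,1\}^j$ for $j_i\le j<j_{i+1}$. Fix such injections and left inverses of them. Define a kernel $\hat p_j$ from $\{0,1\}^{j+1}$ to $\{0,1\}^j$, which applies $q_i$ if $j+1=j_{i+1}$ and otherwise copies the encoded letter. Let $\hat\nu_0$ be the image of $\nu_0$ when $Y_i$ is written at all places $j_i\le j<j_{i+1}$. The projection onto the encoded sequences has expectation 1 in $\hat\nu_0$, and it cuts $\N_{\hat\nu_0}$ down to $\N_{\nu_0}$. So $\N_{\hat\nu_0}$ is a factor stably isomorphic to $\M$.

Third, generating $z'$ bit by bit, we can write $\hat p_j$ in the form (\ref{eq:kernel}), with suitable angles $\phi_s$ in place of $M_s\theta$. Consider intervals $I_s$ on which $M_s\theta$ runs through $[\phi_s,\phi_s+4\pi M_s/M_{s+1}]$ modulo $2\pi$. Such an interval has length $4\pi/M_{s+1}$, so it contains an $I_{s+1}$. The given open interval contains an $I_{s_0}$ for large $s_0$. Take $\theta$ in the intersection of a nested sequence starting there.

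The errors in the angles with $s\ge s_0$ add up to less than $1/20$. So for some $j_0$,
$$\sum_{j\ge j_0}\max_z\,{\rm dist}\bigl(p_j(\cdot|z),\hat p_j(\cdot|z)\bigr)<1/20.$$
Infinitely many disjoint products of consecutive $p_j$ then have diameter at most $3/5$, so $\theta$ is mixing. Moreover, the laws of $(z_j)_{j\ge j_0}$ under $\nu$ and $\hat\nu_0$ are within $1/10$ of each other. The corresponding diagonal states are therefore not disjoint. Both $\nu$ and $\hat\nu_0$ are factor states, the former by Proposition \ref{pro:factor}. Omitting finitely many tensor components preserves factoriality and the stable isomorphism class. Hence $\N_\nu$ is stably isomorphic to $\M$.\epf

\section{Nearest Neighbour Hamiltonians}\label{sec:nn}

\begin{pro}\label{pro:nn}
Let $P_j(\theta)$ be constraint systems whose entries are Laurent polynomials in $e^{i\theta}$ over $\mathbf Q(i)$, computable from $j$. Let $R_k$ be a computable increasing sequence. There is a family (\ref{eq:family}) on a larger chain with the following property. Whenever the $P_j(\theta)$ determine a state $\omega$ and have the gluing property with radii $R_k$, the Hamiltonian $H_\theta$ has exactly one ground state $\varphi$, and
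$$\M_R(\varphi)\cong\M_R(\omega)\otimes B(\ell^2).$$
If $s(\omega)=0$, then $s(\varphi)=0$.
\end{pro}

We add a second chain, in which computing machines appear everywhere as small fluctuations of a gapped vacuum. Each machine tests the constraints one after another. A machine rarely lives long, but every test is reached with positive probability.

\medskip
We begin with the tests. Add an auxiliary qubit at each site, and let $n^{\rm aux}_x$ be the projection onto its value 1. A positive integer multiple of $P_j$ is a sum of unitaries of the form $i^ae^{ib\theta}$ times a tensor product of signed permutation matrices. By doubling the sum and adding cancelling pairs, we may assume that there are $2^m$ terms.

Apply Hadamard gates to $m$ auxiliary qubits, apply the unitary selected by their value, apply Hadamard gates again, and flip a flag qubit if all $m$ qubits are 0. This is the method of linear combinations of unitaries \cite{CW}. If the auxiliary qubits start at 0, the probability of raising the flag is a positive multiple of the expectation of $P_j$.

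With further auxiliary qubits as workspace, this circuit $C_j$ can be built exactly, in some interval $[1,\ell_j]$, from a fixed finite set of gates on neighbouring sites. We need controlled signed permutations, ${\rm diag}(1,i)$, ${\rm diag}(1,e^{i\theta})$, Hadamard, NOT and swap gates, two-qubit gates generating the Toffoli gate \cite{Barenco}, and their inverses. The list of gates is computable from $j$ and does not depend on $\theta$.

Replace $P_j$ by $C_j^*n^{\rm aux}_{y_j}C_j$, where $y_j$ is the site of the flag. Add the constraint $P_0=n^{\rm aux}_1$, with $C_0=1$, $y_0=\ell_0=1$ and $R_0=R_1$. The new system determines the product of $\omega$ with the all-zero state. It has the gluing property with the same radii, since we can reset the auxiliary qubits of the output. We keep the names $P_j$ and $\omega$ for the new objects, and call this chain the {\em data}. Choose computable integers $\lambda_j$ with
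\begin{equation}\label{eq:lambda}
(4R_j+2\ell_j)2^{-\lambda_j}\le2^{-j}.
\end{equation}

Fix a deterministic Turing machine with tape cells $1,2,\ldots$. It starts at cell 1 of a blank tape, moves its head at every step, never leaves the tape, and never halts. Each instruction is labelled by a gate, possibly the identity, which is applied to the data at the two cells between which the head moves. For $j=0,1,\ldots$ the machine computes $C_j$ and $\lambda_j$, waits $\lambda_j$ steps, applies $C_j$, enters a {\em test state} for one step at the cell $y_j$, and then undoes $C_j$.

Include the head and its state in the tape alphabet. An instruction $g$ is then a rewriting $AB\to A'B'$ of adjacent symbols, with exactly one head on each side. Write $\square$ for the blank tape symbol and $A_0$ for the initial symbol carrying the head.

\medskip
Now we add the {\em clock} chain. A clock site is vacant ($\vac$), or holds a seed $\ast$, or holds a pair $[A,g]$ of a tape symbol and a record. The record is an instruction or a dash. A pair may also carry a cursor, which is $\leftarrow$, $\rightarrow$ or an instruction. The rules are listed below. Records which are not displayed are arbitrary and unchanged.
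$$
\begin{array}{lrcll}
1.&\vac\vac\vac&\to&\vac\ast\vac\\
2.&\ast\,\vac\vac&\to&[A_0,-]\,[\square,-]^{\leftarrow}\vac\\
3.&A\,B^{\leftarrow}&\to&A^{\leftarrow}B\\
4.&\vac A^{\leftarrow}&\to&\vac A^{\rightarrow}\\
5.&A^{\rightarrow}B&\to&A\,B^{\rightarrow}&\mbox{if no instruction has left side $AB$}\\
6.&A^{\rightarrow}B&\to&A'B'^{\,g}&\mbox{if $g$ is $AB\to A'B'$}\\
7.&A^gB&\to&A\,B^g&\mbox{if $AB$ is not the right side of $g$}\\
8.&A^g\vac\vac&\to&A\,[\square,g]^{\leftarrow}\vac
\end{array}
$$
Rule 6 carries the gate of $g$, and the other rules carry the identity. A {\em move} is an application of a rule, forwards or backwards. A {\em block} is a maximal interval of occupied sites. We need three properties.

\medskip
(C1) A move concerns one block and keeps its left end. Blocks never merge or split, and only the block $\ast$ can appear or disappear. A site which becomes occupied has a vacant right neighbour.

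(C2) There are distinct words $c_1=\ast,c_2,c_3,\ldots$ such that in a block $c_t$ exactly one move applies backwards, giving $c_{t-1}$, and exactly one applies forwards if there is room, giving $c_{t+1}$. Here $c_0$ is empty.

(C3) Let $U_t$ be the product of the gates applied up to time $t$. It acts on the data sites $1,\ldots,|c_t|$. If $c_t$ shows the $j$-th test state, then $U_t=C_j$ and $|c_t|\ge\lambda_j$. Every test occurs.

\medskip
Property (C1) is read from the table. For (C2) and (C3), follow the cursor. It moves right until it finds the applicable instruction, executes it, carries its name to the right end, stores it in a new cell, and returns. After $n$ instructions the block has grown to length $n+2$, so the next instruction fits inside it. Rule 7 never stops the cursor, since the next pair after rule 6 has no head or has it in the wrong place, and later pairs have no head.

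Backwards, a cursor $g$ is moved by rule 6 or 7, according to whether the pair ending at it is the right side of $g$. A cursor $\rightarrow$ is moved by rule 4 at the left end, and by rule 5 elsewhere. A cursor $\leftarrow$ is moved by rule 3, except at the right end, where the record selects rule 2 or 8. The $c_t$ are distinct, because backward moves are unique and $c_1$ does not recur.

We call the blocks $c_t$ {\em legal}. By (C2), moves take finite illegal blocks to illegal blocks.

Let $T_x$ be the sum over the rules $u\to v$, placed with first site at $x$, of $\ket v\bra u\otimes({\rm gate})$ and its adjoint. Let $T^0_x$ be the same sum without gates. Let $n_x$ be the projection onto the occupied clock states at $x$. Let $Q_x$ be the product of $n^{\rm aux}_x$ with the projection onto the clock symbols at $x$ which show the test state. Set
\begin{equation}\label{eq:H}
H=\sum_xk_x,\quad k_x=n_x-\epsilon T_x+Q_x,\qquad H^0=\sum_xk^0_x,\quad k^0_x=n_x-\epsilon T^0_x.
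\end{equation}
Let $\kappa$ be twice the number of rules, so that $\|T_x\|,\|T^0_x\|\le\kappa$.

By Yarotsky's theorems \cite{Y1,Y2} (see also \cite{HTW}), a sufficiently small finite range perturbation of an on-site Hamiltonian with a non-degenerate gapped ground state has exactly one infinite volume ground state, and this state is gapped. Fix $0<\epsilon\le1/(20\kappa)$ so small that this applies to $H^0$ on the clock chain, and let $\psi$ be its ground state. Then $s(\psi)=0$ and $\M_R(\psi)$ is of type I \cite{Hastings,Matsui}.

The terms of $H$ involve three sites and are affine in $e^{\pm i\theta}$. Grouping the sites in pairs gives a family of the form (\ref{eq:family}). This changes neither the ground states nor the half-chain algebra, so we work with (\ref{eq:H}).

\medskip
Write $\sigma'\approx\sigma$ if the norm of the restriction of $\sigma'-\sigma$ to the complement of $[-n,n]$ decays exponentially in $n$. For such states put
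$$\Delta(\sigma',\sigma)=\sum_x(\sigma'-\sigma)(k_x),\qquad\Delta^0(\sigma',\sigma)=\sum_x(\sigma'-\sigma)(k^0_x).$$

\begin{lmm}\label{lmm:compare}
If $\varphi$ is a ground state of $H$ and $\varphi'\approx\varphi$, then $\Delta(\varphi',\varphi)\ge0$. The same holds for $H^0$ and $\Delta^0$.
\end{lmm}

\pf Let $\B$ be the algebra outside $[-n,n]$, and put $\delta_n=\|(\varphi'-\varphi)|_\B\|$. By \cite{Bures}, some representation of $\B$ contains unit vectors $\xi',\xi$ inducing the two restrictions, with $\|\xi'-\xi\|^2\le\delta_n$. Identify $\xi'$ and its cyclic subspace with the GNS vector of $\varphi'$ and its $\B$-cyclic subspace. Embed the orthogonal complement in its tensor product with the Hilbert space of $[-n,n]$.

Then $\xi$ defines a state of the whole chain which equals $\varphi$ on $\B$ and is within $2\delta_n^{1/2}$ of $\varphi'$. Apply (G1) to this state. The terms meeting $[-n,n]$ have total norm $O(n)$, and $n\delta_n^{1/2}\to0$.\epf

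A state is {\em dilute} if, for some $C$, every interval of length $m$ is fully occupied with probability at most $C2^{-m}$. It is {\em clean} if in addition all blocks are almost surely legal.

For an occupied word $w$, let $q_{x,w}$ be the projection onto the clock word $\vac w\vac$ starting at $x$. Let $K_{x,w}=\ket{\vac\cdots\vac}\bra{\vac w\vac}$ act on the same sites. Put $G_x=\sum_wq_{x,w}$, and for a dilute state $\sigma$ define
$$\mathcal C_x\sigma(A)=\sigma\bigl((1-G_x)A(1-G_x)\bigr)+\sum_w\sigma(K_{x,w}^*AK_{x,w}).$$
Both sums are over illegal $w$ and are taken in the GNS representation. Thus $\mathcal C_x$ deletes an illegal block beginning at $x+1$ and leaves the other blocks alone. It preserves diluteness, with the same constant, and
\begin{equation}\label{eq:clean}
\|\mathcal C_x\sigma-\sigma\|\le3\sigma(G_x)^{1/2},\qquad\|(\mathcal C_x\sigma-\sigma)|_{[-n,n]^c}\|=O(2^{-(n-|x|)/2}).
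\end{equation}
For the second estimate, compare $\mathcal C_x$ with the local channel obtained by keeping only the words for which $q_{x,w}$ is localized in $[-n,n]$.

\begin{lmm}\label{lmm:clean}
(i) For dilute $\sigma$, both $\Delta(\mathcal C_x\sigma,\sigma)$ and $\Delta^0(\mathcal C_x\sigma,\sigma)$ are at most $-\sigma(G_x)/2$.

(ii) Every ground state of $H$ or $H^0$ is clean. In such a state, an interval of length $m$ is fully occupied with probability at most $4^{-m}$.

(iii) $\psi(q_{x,c_t})>0$ for all $x$ and $t$.
\end{lmm}

\pf (i) Put $L=\sum_w|w|\sigma(q_{x,w})\ge\sigma(G_x)$, the sum being over illegal $w$. The terms $n_y$ contribute $-L$, and the terms $Q_y$ contribute at most 0.

By (C1) and (C2), $G_x$ commutes with $T_y$. Let $G'$ be the sum of those $q_{x,w}$ in $G_x$ whose interval meets $[y,y+2]$. The other $q_{x,w}$ and $K_{x,w}$ commute with $T_y$, and so $G'$ does too. Hence the expectation of $T_y$ changes by at most $2\kappa\sigma(G')$. A word $w$ occurs in $G'$ for $|w|+4\le5|w|$ values of $y$. The total is therefore at most $-L+10\epsilon\kappa L\le-L/2$. The same argument applies to $H^0$.

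(ii) Let $\varphi$ be a ground state, and let $F_m$ be the projection onto the event that the sites $x+1,\ldots,x+m$ are occupied, with $F_0=1$. Sum the inequalities $\varphi(K^*[H,K])\ge0$ over $K=\ket{\vac\cdots\vac}\bra w$, where $w$ runs through the occupied words on these sites. The $n_y$ contribute $-m\varphi(F_m)$, and the $Q_y$ contribute at most 0.

There are $m+2$ relevant terms $T_y$. For each of them, $|\sum_K\varphi(K^*T_yK)|\le\kappa\varphi(F_m)$, and $F_mT_y=F_mT_yF_{m-1}$ by (C1). The Schwarz inequality gives
$$m\,\varphi(F_m)\le2\epsilon\kappa(m+2)\,\varphi(F_m)^{1/2}\varphi(F_{m-1})^{1/2}.$$
So $\varphi(F_m)\le(6\epsilon\kappa)^2\varphi(F_{m-1})\le\varphi(F_{m-1})/4$. Now (i) and Lemma \ref{lmm:compare} give $\varphi(G_x)=0$.

(iii) The finite volume Hamiltonians of $H^0$ have non-positive off-diagonal entries, and hence ground vectors with non-negative entries. Their limit is $\psi$, so $\psi(\ket{w'}\bra w)\ge0$ for all words $w,w'$ on an interval.

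Suppose that $w$ and $w'$ differ by one move inside the interval and that $w$ has probability zero. Then $A=\ket{w'}\bra w$ annihilates the GNS vector, and
$$0=\psi([H^0,A])=\epsilon\sum_y\psi(AT^0_y)\ge\epsilon\,\psi(\ket{w'}\bra{w'}).$$
So positivity of the probability is preserved by moves. Since $\psi$ is clean, there are intervals containing any given one which carry a word of positive probability with vacant ends and only legal blocks. Moves connect this word to the vacant word, and the vacant word to the word with the single block $c_t$ at the required place.\epf

We next remove the gates by a change of variables. The unitaries
$$W_{x,t}=q_{x,c_t}\otimes\tau_x(U_t)+1-q_{x,c_t}$$
commute with each other, because distinct overlapping blocks exclude each other. For a finite set $\Lambda$, let $W_\Lambda$ be the product of those localized in $\Lambda$.

Let $A$ be localized in an interval $I$ which is surrounded by two collars of $m$ sites inside $\Lambda$. Let $F$ be the projection onto the event that each collar contains a vacancy. Then
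\begin{equation}\label{eq:stable}
FW_{\Lambda'}^*AW_{\Lambda'}=FW_\Lambda^*AW_\Lambda\qquad(\Lambda'\supset\Lambda).
\end{equation}
Indeed, each additional factor is either disjoint from $I$, or belongs to a block filling a collar and so acts trivially on the range of $F$. The same holds if $I$ is a union of two intervals. Hence, for dilute $\sigma$, the limit
$$\Gamma\sigma(A)=\lim_{\Lambda\uparrow\Z}\sigma(W_\Lambda^*AW_\Lambda)$$
exists, with error $O(2^{-m})\|A\|$.

It follows that $\Gamma$ is an affine bijection of the dilute states, whose inverse is defined in the same way with $W_\Lambda^*$. Both maps commute with translations and preserve the law of the clock configuration. By the error bound they preserve the relation $\approx$, and they are weakly$^*$ continuous on the states with a given constant $C$.

The map $\Gamma$ also preserves mean entropy. Indeed, conjugation by $W_{[1,L]}$ preserves the entropy on $[1,L]$, and it reproduces $\Gamma\sigma$ up to $o(1)$ in norm on $[\sqrt L,L-\sqrt L]$.

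On a configuration whose blocks near $x$ are legal and lie well inside $\Lambda$, the operator $W_\Lambda^*T_xW_\Lambda$ acts as $T^0_x$. This follows from (C2) and the definition of $U_t$. So $\Gamma\sigma(T_x)=\sigma(T^0_x)$ for clean $\sigma$. By (C3), the terms $Q_y$ turn into the projections
$$B_{x,j}=\sum_{t:\ c_t\text{ shows test }j}q_{x,c_t}\otimes\tau_x(P_j).$$
More precisely, for clean $\sigma$,
\begin{equation}\label{eq:energy1}
\Gamma\sigma(k_y)=\sigma(k^0_y)+\sum_j\sigma(B_{y-y_j,j}).
\end{equation}
For clean $\sigma'\approx\sigma$ we obtain
\begin{equation}\label{eq:energy2}
\Delta(\Gamma\sigma',\Gamma\sigma)=\Delta^0(\sigma',\sigma)+\sum_{x,j}(\sigma'-\sigma)(B_{x,j}).
\end{equation}
The last sum converges absolutely. Blocks longer than $|x|/2$ are controlled by diluteness, and shorter ones by the relation $\approx$.

\bigskip\noindent
{\it Proof of Proposition \ref{pro:nn}.} Let $\varphi$ be a ground state of $H$. By Lemma \ref{lmm:clean}, $\varphi=\Gamma\sigma$ with $\sigma$ clean. We shall show that $\sigma=\psi\otimes\omega$.

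It is enough to show that the clock marginal of $\sigma$ is $\psi$ and that all $\sigma(B_{x,j})$ vanish. For then $\sigma=\psi\otimes\omega'$, since $\psi$ is pure, and $\omega'$ satisfies every constraint by Lemma \ref{lmm:clean} (iii).

Suppose first that $\varphi$ is translationally invariant. By (\ref{eq:energy1}), the state $\Gamma(\psi\otimes\omega)$ has mean energy $\psi(k^0_0)$. So (G2) gives
$$\sigma(k^0_0)+\sum_j\sigma(B_{0,j})\le\psi(k^0_0).$$
By (G2) for $H^0$, the clock marginal is $\psi$ and the $\sigma(B_{0,j})$ vanish. Thus $\Gamma(\psi\otimes\omega)$ is the only invariant ground state.

Now let $\varphi$ be any ground state. The averages of its translates converge to $\Gamma(\psi\otimes\omega)$ in both directions, so those of $\sigma$ converge to $\psi\otimes\omega$. Let $\sigma'\approx\sigma$ be clean, with constant $C$. Apply Lemma \ref{lmm:repair} to $\sigma'$, with $\B$ the clock algebra. The resulting state $\tilde\sigma$ has the same clock marginal as $\sigma'$, and $\tilde\sigma\approx\sigma$. By Lemma \ref{lmm:compare} and (\ref{eq:energy2}),
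$$0\le\Delta^0(\sigma',\sigma)+\sum_{x,j}(\tilde\sigma-\sigma)(B_{x,j}).$$
The terms for which $\tau_x(P_j)$ does not meet $I$ equal $(\sigma'-\sigma)(B_{x,j})$, and their sum tends to zero as $L\to\infty$. In the other terms we use $\tilde\sigma(B_{x,j})\le C2^{-\lambda_j}$ for $j>k$. By (\ref{eq:lambda}), the total contribution of $\tilde\sigma$ to these terms is at most $\delta+C2^{-k}$. Letting $L\to\infty$, $\delta\to0$ and $k\to\infty$, we get
\begin{equation}\label{eq:key}
\sum_{x,j}\sigma(B_{x,j})\le\Delta^0(\sigma',\sigma).
\end{equation}
The choice $\sigma'=\sigma$ shows that all $\sigma(B_{x,j})$ vanish.

Next let $\eta$ be obtained from $\sigma$ by a channel acting on finitely many clock sites. An interval of length $m$ contains one of length $m/2-O(1)$ which avoids these sites. So $\eta$ is dilute, by the bound $4^{-m}$. Since $\sigma$ is clean, $\eta(G_x)$ decays exponentially in $|x|$.

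Apply $\mathcal C_0,\mathcal C_1,\mathcal C_{-1},\mathcal C_2,\ldots$ successively to $\eta$. By (\ref{eq:clean}), these states converge in norm to a clean state $\sigma'$, and they satisfy the bound defining $\approx\sigma$ uniformly. By Lemma \ref{lmm:clean} (i) and dominated convergence, $\Delta^0(\sigma',\eta)\le0$. Hence (\ref{eq:key}) gives $\Delta^0(\eta,\sigma)\ge0$.

Differentiate this inequality along the semigroups with generators
$$A\mapsto\pm i[K^*K,A]\qquad\mbox{and}\qquad A\mapsto K^*AK-\tfrac12(K^*KA+AK^*K),$$
where $K$ is a local clock operator. We obtain $\sigma([H^0,K^*K])=0$, and then $\sigma(K^*[H^0,K])\ge0$. So the clock marginal of $\sigma$ is a ground state of $H^0$, and equals $\psi$. This proves uniqueness. It also gives $s(\varphi)=s(\psi)+s(\omega)=s(\omega)$, before the sites are grouped in pairs.

It remains to identify the factor. In the GNS representation of $\sigma=\psi\otimes\omega$, the projections onto the events that $[m,n]$ contains a vacancy increase strongly to 1 as $n\to\infty$. So, by the argument for (\ref{eq:stable}), the strong limit
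$$\pi(A)=\lim_{n\to\infty}W_{[1,n]}^*AW_{[1,n]}$$
exists for local $A$ in the right half-chain. It defines a representation with values in $\M_R(\sigma)$. The same argument gives $A=\lim_n\pi(W_{[1,n]}AW_{[1,n]}^*)$, so $\pi$ generates $\M_R(\sigma)$.

Let $F=1-n_1$. A factor $W_{x,t}$ which is not localized in $[1,\infty)$ commutes with $FAF$. Hence
$$\varphi(FAF)=\sigma(F\pi(A)F).$$
This functional is not zero. The two factor representations of the right half-chain are therefore not disjoint, and
$$\M_R(\varphi)\cong\M_R(\sigma)=\M_R(\psi)\otimes\M_R(\omega).$$
The clock and the auxiliary qubits contribute factors of type $\mathrm I_\infty$.
{\it End of Proof of Proposition \ref{pro:nn}.}

\section{Proof of Theorem \ref{th:main}}

Apply Proposition \ref{pro:nn} to the constraints (\ref{eq:constraint}) and the radii of Lemma \ref{lmm:glue}. This fixes $d$, $h_0$ and $h_1$, independently of $\M$.

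Given $\M$ and an open interval, choose $\theta$ by Lemma \ref{lmm:theta}. By Proposition \ref{pro:unique} and Lemma \ref{lmm:glue}, the constraints determine $\omega_\theta$ and have the gluing property. So $H_\theta$ has a unique ground state $\varphi$. Proposition \ref{pro:factor} gives
$$\M_R(\varphi)\cong\mathcal R\otimes\N_\nu\otimes B(\ell^2)\cong\mathcal R\otimes\M\cong\M.$$
The last isomorphism holds for every injective factor with separable predual which is not of type I \cite{Connes,Haagerup,Krieger}. Finally, $s(\omega_\theta)=0$ by Lemma \ref{lmm:basic} (iii). Hence $s(\varphi)=0$, and Haag duality follows from the result quoted in Remark \ref{rmk:duality}.\epf

\noindent{\bf Proof of Corollary \ref{cor:list}.}
Theorem \ref{th:main} gives (i)$\Rightarrow$(iii), except for type $\mathrm I_\infty$, which is obtained from an on-site Hamiltonian. The implication (iii)$\Rightarrow$(ii) is clear. In the situation of (ii), $\M_R(\varphi)$ is a factor on a separable Hilbert space, generated by an increasing sequence of matrix algebras, so it is injective. It is infinite by Proposition 5.3 of \cite{KMSW1}.\epf

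\noindent{\bf Proof of Theorem \ref{th:ff}.}
Choose $\theta$ as above. The factor $\M_R(\omega_\theta)$ is infinite and stably isomorphic to $\M$, so it is isomorphic to $\M$. By Proposition \ref{pro:ff}, $\omega_\theta$ is the unique ground state of $\sum_{J,x}w_J\tau_x(P_J)$ for every sufficiently small sequence of positive weights $w_J$. Each term is positive and has expectation zero in $\omega_\theta$.\epf

\end{document}
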